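\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dee}{\mathrm{d}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\err}{err}
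\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Sofic approximations and the hard disk phase transition at every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hard disk model in the hyperbolic plane has a phase transition for every radius. We do so by showing that, for every radius, packing density and sofic entropy depend on the choice of sofic approximation to $\PSL(2,\R)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\HH$ be the hyperbolic plane and let $d>0$. A {\bf $d$-packing} is a set $P\subset\HH$ whose points, called {\bf centers}, are pairwise at distance at least $d$. So the open disks of radius $d/2$ around the centers are disjoint. The space $X_d$ of all $d$-packings is compact in the Chabauty topology, and $G=\PSL(2,\R)$ acts on it continuously. The {\bf density} $\den(\mu)$ of an invariant probability measure $\mu$ on $X_d$ is the expected number of centers per unit area. It is a continuous function of $\mu$. The measures which maximize it are the optimally dense packings of Bowen and Radin \cite{BR03}.

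The hard disk model has one more parameter, the {\bf activity} $\lambda>0$. A probability measure on $X_d$ is a {\bf Gibbs measure} if the following holds for every bounded Borel set $B\subset \HH$. Given $P\setminus B$, the set $P\cap B$ is a Poisson process of intensity $\lambda$ on $B$, conditioned to form a $d$-packing together with $P\setminus B$. For small $\lambda$ there is only one Gibbs measure (see \cite{MP21}). The model has a {\bf phase transition} if for some $\lambda$ there is more than one.

In Euclidean space, a phase transition has been expected since the early simulations \cite{AW62}, and proving that one exists is a well-known open problem. In $\HH$, Bowen, Michelen and Perkins recently proved that phase transitions do occur \cite{BMP26}. They use annealed sofic entropy to separate lattice packings from weak limits of Bernoulli factors. To our knowledge this approach reaches only radii near the special values at which a lattice packing is known to be optimal. For other radii, and in particular for all small ones, the optimal packings are unknown. This paper settles every radius, by an argument which does not identify the optimal packings.

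\begin{thm}\label{thm:gibbs}
For every $d>0$ there exist $\lambda_0,\delta>0$ such that for every $\lambda\ge\lambda_0$ there are two $G$-invariant Gibbs measures on $X_d$ with activity $\lambda$ whose densities differ by at least $\delta$.
\end{thm}

After rescaling, this says that unit disks have a phase transition in the plane of constant curvature $K$ for every $K<0$, however close to zero.

\subsection{Hyperbolic surfaces as sofic approximations}

A {\bf surface} will mean a quotient $S=\G\backslash\HH$ by a torsion-free lattice $\G<G$. Its area is denoted $|S|$. We write $S_n\to\HH$ if, for every $R$, the proportion of $S_n$ with injectivity radius less than $R$ tends to zero. This is Benjamini--Schramm convergence \cite{ABB17}. It implies that the spaces $G/\G_n$ form a sofic approximation to $G$ in the sense of \cite{BB22}.

A $d$-packing of $S$ is a $\G$-invariant $d$-packing $P$ of $\HH$. Its density is $|P|/|S|$, where $|P|$ is the number of orbits of centers. Let $N(S,d)$ be the largest density of a $d$-packing of $S$. Our other results all follow from the next one, which says that $N(S,d)$ is not determined by local geometry.

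\begin{thm}\label{thm:gap}
For every $d>0$ there exist $\eps\in(0,d)$, numbers $0<a_0<a_1$ and sequences $S_n\to\HH$ and $S_n'\to\HH$ such that for all $n$,
$$N(S_n,d-\eps)\le a_0<a_1\le N(S_n',d+\eps).$$
\end{thm}

There is a classical analogue for graphs: a random regular graph has smaller independent sets than a bipartite regular graph of large girth, although both converge to the tree \cite{Bol81}. The difficulty for disks is that no analogue of the bipartite graph is known at a general radius.

Theorem \ref{thm:gap} also gives a phase transition in the thermodynamic sense. The {\bf partition function} of $S$ is $Z(S,\lambda)=\sum_{k\ge0} \lambda^kV_k/k!$, where $V_k$ is the volume of the set of $k$-tuples in $S^k$ which lift to a $d$-packing.

\begin{cor}\label{cor:pressure}
For every $d>0$ there is a sequence of surfaces converging to $\HH$ along which $|S|^{-1}\log Z(S,\lambda)$ converges to a function of $\lambda\in(0,\infty)$ that is not real analytic.
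\end{cor}

\subsection{Sofic entropy of packings}

Bowen introduced sofic entropy for locally compact groups in \cite{Bow23}. We recall the definition for $\Si=(G/\G_n)_n$ and a closed set $A\subset\Prob(X_d)$. Fix a metric $\rho$ on $X_d$. The distance between two maps $G/\G_n\to X_d$ is the average of $\rho$. Let $U\subset G$ be pre-compact, $\delta>0$, and $\cO\supset A$ open. Let $\Map_n(U,\delta,\cO)$ consist of the measurable maps $\Phi:G/\G_n\to X_d$ which push normalized volume into $\cO$, and for which $\Phi\circ g$ and $g\circ\Phi$ are within $\delta$ for all $g\in U$. Then
$$h_\Si(G,X_d,A)=\sup_{\eta>0}\ \inf_{U,\delta,\cO}\ \limsup_{n\to\infty}\frac{\log\Sep_\eta(\Map_n(U,\delta,\cO))}{\vol(G/\G_n)},$$
where $\Sep_\eta$ is the largest size of an $\eta$-separated subset. Taking $A=\{\mu\}$ gives the measure entropy of $\mu$.

For countable groups, sofic entropy is known to depend on the approximation (see \cite{ABL22}). Disk packings of any radius show the most extreme form of this dependence.

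\begin{thm}\label{thm:entropy}
Let $\Si,\Si'$ be the sofic approximations given by Theorem \ref{thm:gap}. Let $A$ be the set of invariant probability measures on $X_d$ with density at least $a_1$. Then
$$h_\Si(G,X_d,A)=-\infty,\qquad h_{\Si'}(G,X_d,A)=+\infty.$$
\end{thm}

By the variational principle of \cite{Bow23}, $A$ contains measures of arbitrarily large $\Si'$-entropy. Another consequence is that local randomized algorithms cannot approach the optimal density.

\begin{cor}\label{cor:poisson}
For every $d>0$, each optimally dense measure on $X_d$ has $\Si$-entropy $-\infty$, and is not a weak* limit of factors of a Poisson process on $G$.
\end{cor}

\subsection{About the proofs}

Suppose that all surfaces close to $\HH$ can be packed equally well. We reach a contradiction in three steps.

First, no deformation of the hyperbolic metric can pull all the disks of a densest packing apart, because the slack could be gathered into holes for new disks. By duality, the nearly touching pairs carry nonnegative weights whose total weighted length is almost critical under all deformations. Such weights are called a stress. This duality is familiar from the rigidity theory of packings \cite{Con88}. Here we let the surface move along with the disks.

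Second, we rule out that the stress lives on a vanishing fraction of the surface. This is the main obstacle. Criticality with respect to the metric makes the stress, approximately, the bending measure of a positive piecewise linear function $\phi$, as in the classical constructions of Airy and Maxwell. Positivity forces $|\nabla\phi|\le\phi$. So the Rayleigh quotient of $\sqrt\phi$ is at most $1/4$, which is exactly the bottom of the spectrum of $\HH$. The creases of $\phi$ allow a strict improvement. Therefore the stress is spread out on surfaces whose spectral gap is close to $1/4$. Such surfaces exist by a theorem of Hide and Magee \cite{HM23}.

Third, we perturb such a surface in a family whose dimension is proportional to its area. There are only exponentially many combinatorial types of packing. So two substantially different surfaces carry packings of the same type. Lengths are convex along the shearing path between them, by the argument of Kerckhoff \cite{Ker83} (see also \cite{BBFS13}, and \cite{KT21} for weighted graphs). Together with the stress, convexity forces the surfaces to agree along a positive fraction of their gluings. This is the contradiction.

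The idea of deducing non-uniqueness from the failure of dense packings to exist on some sofic approximation is taken from \cite{BMP26}. We do not use the results of that paper.

\subsection{Organization}

\begin{itemize}
\item \S\ref{S:prelim} shows how to insert disks and constructs the family of surfaces;
\item \S\ref{S:stress} produces stresses;
\item \S\ref{S:spread} proves that they are spread out;
\item \S\ref{S:rigid} proves Theorem \ref{thm:gap};
\item \S\ref{S:app} derives the statements about Gibbs measures and entropy;
\item \S\ref{S:oq} poses some questions;
\item \S\ref{S:ni} collects the notation.
\end{itemize}

\section{Preliminaries on packings and surfaces}\label{S:prelim}

\subsection{Conventions}

Fix $d>0$. The letters $C$ and $c$ denote positive constants which depend only on $d$ and may change from line to line. Let $\bg$ be the hyperbolic metric, $o\in\HH$ a base point, and $B(x,R)$ the open ball in $\HH$, whose area is $|B_R|$. The Laplacian is $\Delta=\tr\Hess$.

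We identify objects on $S=\G\backslash\HH$ with their $\G$-invariant lifts. Local estimates are always made in $\HH$, so they do not depend on the injectivity radius. We turn them into global estimates with the identity
\begin{equation}\label{E:avg}
\int_S\left(\int_{B(x,R)}u\right)\dee x=|B_R|\int_Su\qquad(u\ge0).
\end{equation}
Note that $S_n\to\HH$ is preserved when each $S_n$ is replaced by a uniformly bi-Lipschitz equivalent surface.

\subsection{Inserting disks}

For $\eps>0$ let $a(\eps)$ be the supremum of $\limsup_nN(S_n,d+\eps)$ over all sequences $S_n\to\HH$. Let
$$a_*=\sup_{\eps>0}a(\eps).$$
This number is positive and at most $1/|B_{d/2}|$.

\begin{lem}\label{L:room}
For every $\eps>0$ we have $a(\eps)<a_*$.
\end{lem}

\begin{proof}
Put $d'=d+\eps/2$, and choose $R>d'$ with $R/(R-d')\le(d+\eps)/d'$. Let $P$ be a $(d+\eps)$-packing of a surface $S$, at least half of which has injectivity radius greater than $R$. Let $Y$ be a maximal $2R$-separated set of points of $S\setminus P$ with injectivity radius greater than $R$. Then $|Y|\ge|S|/(2|B_{2R}|)$.

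Define $F:\HH\to\HH$ to be the identity outside the balls $B(y,R)$, $y\in Y$. In polar coordinates on such a ball, $F$ preserves the angle, collapses the radii in $[0,d']$ to $0$, and maps $[d',R]$ affinely onto $[0,R]$. Since $F$ does not increase the radius, it does not expand the angular direction. So $F$ is $R/(R-d')$-Lipschitz.

It follows that $F^{-1}(P)\cup Y$ is a $d'$-packing of $S$ with $|P|+|Y|$ centers. Thus $a(\eps/2)\ge a(\eps)+1/(2|B_{2R}|)$.
\end{proof}

\subsection{A family of surfaces with nearly optimal spectral gap}\label{S:family}

We say $S$ has {\bf gap $\beta$} if every $u\in W^{1,2}(S)$ satisfies
\begin{equation}\label{E:gap}
\int_S|\nabla u|^2\ge\beta\left(\int_Su^2-\frac1{|S|}\Big(\int_Su\Big)^2\right).
\end{equation}
A bi-Lipschitz map with constant near $1$ changes the best $\beta$ by a factor near $1$.

\begin{thm}[Hide--Magee \cite{HM23}]\label{thm:HM}
Let $S$ be a non-compact hyperbolic surface of finite area and let $\beta<1/4$. With probability tending to $1$ as $n\to\infty$, a uniformly random degree $n$ cover of $S$ has the same spectrum as $S$ in $[0,\beta)$, with the same multiplicities.
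\end{thm}

We apply this to the thrice-punctured sphere, which has no spectrum in $(0,1/4)$ (see \cite{OR09}). Its random covers converge to $\HH$ in probability, because random Schreier graphs of a free group converge locally to the tree. So for each $\beta<1/4$ and all large $n$ there are connected degree $n$ covers $S_{n,0}$ which have gap $\beta$ and satisfy $S_{n,0}\to\HH$.

The surface $S_{n,0}$ has area $2\pi n$. It is glued from $2n$ ideal triangles with zero shear. Let $\cC_n$ be the set of $3n$ {\bf sides} of this triangulation. We vary the gluing with Penner's coordinates \cite{Pen87}. Let $\tau>0$ be small and let $w\in[0,\tau]^{\cC_n}$. In each triangle, draw horocycles around the three vertices so that the part of each side $j$ between its two horocycles has length $w_j$. Glue the triangles so that the horocycles match. The result is a complete surface $S_{n,w}$ of area $2\pi n$. The spikes cut off by the horocycles assemble in $\HH$ into horoballs with disjoint interiors.

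\begin{lem}\label{L:family}
Let $s_j(w)$ be the shear of $S_{n,w}$ along the side $j$.
\begin{enumerate}
\item $s_j(w)$ is half the alternating sum of $w$ over the four sides of the quadrilateral with diagonal $j$.
\item The sum of $s_j(w)$ over any number of consecutive sides with a common ideal vertex is at most $3\tau$ in absolute value.
\item There is a $(1+C\tau)$-bi-Lipschitz map $F_w:S_{n,0}\to S_{n,w}$ which takes each triangle to itself and moves its points a distance at most $C\tau$ within that triangle.
\end{enumerate}
\end{lem}

\begin{proof}
Place a triangle in the upper half-plane with vertices $0,1,\infty$. The horocycle at $\infty$ has height $y_0=\exp((w_1+w_2-w_3)/2)$, where $w_1,w_2$ belong to the vertical sides. The shear along a side is the difference between the values of $\log y_0$ in the two corners at one of its ends. This gives (1), and (2) follows by telescoping.

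For (3), define $F_w$ by $x+iy\mapsto x+iy_0y$ on the spike $\{y\ge2\}$, and likewise on the other two spikes. Use affine maps on the remaining segments of the sides. These maps respect the gluing. What is left of the triangle is a fixed compact hexagon. On its boundary, $F_w$ differs from the identity by $O(\tau)$ in Lipschitz norm, so $F_w$ extends over the hexagon with the same bound.
\end{proof}

\section{Dense packings carry stress}\label{S:stress}

Let $q$ be a smooth symmetric $2$-tensor on $\HH$. We write $\|q\|$ for its $C^4$ norm, which we assume finite. The derivative at $t=0$ of the curvature of $\bg+tq$ is
$$\dot K(q)=\tfrac12\left(\dv\dv q-\Delta\tr q+\tr q\right).$$
In particular $\dot K(2u\bg)=(2-\Delta)u$ for a function $u$.

Let $\cG$ be the kernel of $(2-\Delta)^{-1}$ on $\HH$. It is a positive function of the distance $r$, and has integral $1/2$. As $r\to0$ we have $\cG\asymp\log(1/r)$ and $|\cG'|\asymp1/r$. As $r\to\infty$, both $\cG$ and $|\cG'|$ are comparable to $e^{-2r}$. Put
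$$u_q=-\cG*\dot K(q),\qquad \hat q=q+2u_q\bg.$$
Then $\dot K(\hat q)=0$. Since $|u_q|\le C\|q\|$, the interior Schauder estimates give $\|\hat q\|_{C^2}\le C\|q\|$. For a geodesic segment $e$ with unit tangent $v$, the first variation of its length in the direction $\hat q$ is
$$\Lambda_e(q)=\int_e\left(\tfrac12q(v,v)+u_q\right)\dee s.$$

\begin{defn}\label{D:stress}
Let $0<\kappa\le\min(1,d/2)$ and let $P$ be a $(d-\kappa)$-packing of $S=\G\backslash\HH$. An {\bf edge} is a geodesic segment in $\HH$ of length at most $d+\kappa$ joining two centers. Let $E$ be the set of edges. A {\bf $\kappa$-stress} is a $\G$-invariant function $\omega:E\to[0,\infty)$ such that
$$\sum_{e\in \G\backslash E}\omega_e=|S|,\qquad\Big|\sum_{e\in \G\backslash E}\omega_e\Lambda_e(q)\Big|\le\kappa\,|S|\,\|q\|$$
for every $\G$-invariant tensor $q$.
\end{defn}

The set $\G\backslash E$ is finite, and at most $C$ edges meet any ball of radius $2$ in $\HH$.

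\begin{prop}\label{P:stress}
Let $S_n\to\HH$ and $\eps_n\to0$. Let $P_n$ be a $(d-\eps_n)$-packing of $S_n$ with density at least $a_*-\eps_n$. Then for each $\kappa$, the packing $P_n$ has a $\kappa$-stress for all large $n$.
\end{prop}

\begin{proof}
Fix $\kappa$. After passing to a subsequence, suppose that no $P_n$ has a $\kappa$-stress. The set of vectors $(\Lambda_e(q))_{e\in \G\backslash E}$, for invariant $q$ with $\|q\|\le1$, is convex and symmetric. If it missed the open orthant on which all coordinates exceed $\kappa$, then a separating hyperplane would provide a $\kappa$-stress. So there is an invariant $q$ with $\|q\|\le1$ and $\Lambda_e(q)>\kappa$ for every edge. (If there are no edges, take $q=0$.)

Consider the complete metric $\bg_t=\bg+t\hat q$ for small $t>0$. Its curvature is within $Ct^2$ of $-1$. Let $\bg_t^*$ be the complete hyperbolic metric in its conformal class. The Ahlfors--Yau Schwarz lemma \cite{Yau78} says that if two metrics on a surface are conformal, the first is complete with curvature at least $-k_1$, and the second has curvature at most $-k_2<0$, then the second is at most $k_1/k_2$ times the first. Applying it in both directions gives
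$$(1-Ct^2)\bg_t\le\bg_t^*\le(1+Ct^2)\bg_t.$$
So $S_n^*=(S_n,\bg_t^*)$ is uniformly bi-Lipschitz equivalent to $S_n$. Hence $S_n^*\to\HH$, and $|S_n^*|=|S_n|$ by Gauss--Bonnet.

Let $e$ be an edge. The $\bg_t$-geodesic joining its endpoints has $\bg$-geodesic curvature at most $Ct$. So it is within $Ct$ of $e$ in the $C^1$ sense. Its $\bg$-length is at least that of $e$. Therefore its $\bg_t$-length is at least $d-\eps_n+t\Lambda_e(q)-Ct^2$. So the endpoints of $e$ are at $\bg_t^*$-distance at least
$$d-\eps_n+t\kappa-Ct^2.$$
Two centers which are not joined by an edge are at $\bg_t^*$-distance at least $(1-Ct)(d+\kappa)$.

Now fix $t$ small in terms of $\kappa$ and $d$. There is an $\eps>0$ such that $P_n$ is a $(d+\eps)$-packing of $S_n^*$ for all large $n$. Thus $a(\eps)\ge a_*$, contradicting Lemma \ref{L:room}.
\end{proof}

\section{Stresses are spread out}\label{S:spread}

Let $\omega$ be a $\kappa$-stress. Let $\dee s_e$ be length measure on the edge $e$, and let $\nu_e$ be its unit conormal. Define
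$$m=\sum_{e\in E}\omega_e\,\dee s_e,\qquad\sigma=\sum_{e\in E}\omega_e\,\nu_e\otimes\nu_e\,\dee s_e,\qquad\phi=\cG*m.$$
We call $\phi$ the {\bf potential} of the stress. It is positive and $\G$-invariant. Away from the edges it satisfies $\Delta\phi=2\phi$. Because $\int_S\phi=m(S)/2$,
\begin{equation}\label{E:mass}
c|S|\le\int_S\phi\le C|S|.
\end{equation}
This section proves that the mass in (\ref{E:mass}) cannot all escape into a small set.

\begin{prop}\label{P:spread}
There is $\beta_0\in(0,1/4)$, depending only on $d$, with the following property. Let $S_n$ have gap $\beta_0$, and let $\phi_n$ be the potential of a $\kappa_n$-stress on $S_n$, where $\kappa_n\to0$. Then
$$\liminf_{n\to\infty}\frac1{|S_n|}\int_{S_n}\sqrt{\phi_n}>0.$$
\end{prop}

\subsection{Local estimates}

We write $\dist(x,E)$ for the distance from $x$ to the union of the edges.

\begin{lem}\label{L:local}
We have $\omega_e\le C\phi(x)$ whenever $x\in e$, and
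$$|\nabla\log\phi(x)|\le C\left(1+\log^+\frac1{\dist(x,E)}\right).$$
Consequently $\int_{B(x,1)}|\nabla\log\phi|^4\le C$ for every $x$. Moreover $\log\phi$ is uniformly H\"older on unit balls, and $\phi(y)\le C\phi(x)$ whenever $\dist(x,y)\le1$.
\end{lem}

\begin{proof}
Write $\phi=\sum_e\omega_e\phi_e$ with $\phi_e=\cG*\dee s_e$. The length of $e$ lies between $d/2$ and $d+1$. So the bounds on $\cG$ give
$$\phi_e(x)\asymp \exp(-2\dist(x,e)),\qquad|\nabla\phi_e(x)|\le C\phi_e(x)\left(1+\log^+\frac1{\dist(x,e)}\right).$$
The first two assertions follow. The $L^4$ bound holds because at most $C$ edges meet $B(x,2)$. The rest is Morrey's inequality.
\end{proof}

Next we express criticality as a differential equation. Define the tensor-valued distribution
$$D=\phi\,\bg-\Hess\phi-\sigma.$$

\begin{lem}\label{L:airy}
There is a $\G$-invariant function $\err\ge0$ with $\int_S\err\le C\kappa|S|$ such that
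$$|\langle D,q\rangle|\le C\|q\|\int_{B(x,R+1)}\err$$
for every tensor $q$ on $\HH$ supported in $B(x,R)$.
\end{lem}

\begin{proof}
Let $q$ be compactly supported in $\HH$. Then $\int u_q\,\dee m=-\int\phi\,\dot K(q)$. Since $\Delta\phi=2\phi-m$, integration by parts gives
\begin{equation}\label{E:adjoint}
2\sum_{e\in E}\omega_e\Lambda_e(q)=\big\langle m\bg-\sigma-\Hess\phi+(\Delta\phi)\bg-\phi\bg,\ q\big\rangle=\langle D,q\rangle.
\end{equation}

Let $\err(x)$ be the supremum of $\langle D,q\rangle$ over all $q$ supported in $B(x,1)$ with $\|q\|\le1$. Choose such tensors $q_x$ with $\langle D,q_x\rangle\ge\err(x)/2$. This can be done measurably on a fundamental domain and then extended equivariantly. The tensor $\bar q=\int_\HH q_x\,\dee x$ is $\G$-invariant and satisfies $\|\bar q\|\le C$. Definition \ref{D:stress} applies to it, if necessary after smoothing. Unfolding and using (\ref{E:adjoint}),
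$$\int_S\err\le4\int_S\sum_{e\in E}\omega_e\Lambda_e(q_x)\,\dee x=4\sum_{e\in \G\backslash E}\omega_e\Lambda_e(\bar q)\le C\kappa|S|.$$

Finally, let $\chi_y$ be a smooth radial bump of integral $1$ supported in $B(y,1)$. The last assertion follows by writing $q=\int\chi_yq\,\dee y$.
\end{proof}

\subsection{Limits of potentials}\label{S:limits}

To {\bf view} a structure on $S$ from a point $x$ means to lift it to $\HH$, move a lift of $x$ to $o$ by an isometry, and rotate about $o$ by a uniformly random angle. Let $\omega_n$ be $\kappa_n$-stresses on surfaces $S_n$, with $\kappa_n\to0$. We view the centers, edges, weights and potential from a random point $x_n$, chosen in one of two ways.
\begin{itemize}
\item In the {\bf uniform view}, $x_n$ is uniform in $S_n$.
\item In the {\bf weighted view}, $x_n$ has probability density proportional to $\phi_n$, and we divide the weights and the potential by $\phi_n(x_n)$.
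\end{itemize}
In both cases the potential at $o$ has bounded expectation. By Lemma \ref{L:local}, the views are tight for local convergence of the weighted edges and locally uniform convergence of the potentials.

\begin{lem}\label{L:limit}
In either view, every subsequential limit almost surely satisfies
\begin{equation}\label{E:airy}
\phi\,\bg-\Hess\phi=\sigma.
\end{equation}
Moreover, either $\phi$ vanishes identically, or $\phi>0$ everywhere and $|\nabla\phi|\le\phi$ almost everywhere.
\end{lem}

\begin{proof}
In the uniform view, $\E\int_{B(x_n,R)}\err\le C\kappa_n|B_R|$ by (\ref{E:avg}). In the weighted view, the same bound holds for the expectation of $\phi_n(x_n)^{-1}\int_{B(x_n,R)}\err$, by (\ref{E:mass}). So Lemma \ref{L:airy} gives (\ref{E:airy}).

By Lemma \ref{L:local}, a limit which is positive at one point is positive everywhere. Since $\sigma\ge0$, equation (\ref{E:airy}) implies $\phi''\le\phi$ along every geodesic. (Equivalently, $\phi/\cosh\dist(o,\cdot)$ is concave in the Klein model.) Along a unit speed geodesic through a point of differentiability we therefore have
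$$0<\phi(s)\le\phi(0)\cosh s+\phi'(0)\sinh s\qquad(s\in\R).$$
Letting $s\to\pm\infty$ shows $|\phi'(0)|\le\phi(0)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:spread}}

\begin{proof}[Proof of Proposition \ref{P:spread}]
We omit the index $n$ and put $f=\sqrt\phi$. By Lemma \ref{L:local} and (\ref{E:avg}), $\int_S|\nabla f|^2\le C|S|$.

\medskip\noindent{\bf Claim 1}. $\int_S\left(|\nabla f|^2-\tfrac14f^2\right)^+=o(|S|)$.

\begin{proof}[Proof of Claim 1]
Let $J(x)=\int_{B(x,1)}(|\nabla\log\phi|^2-1)^+$. By Lemma \ref{L:local}, $J\le C$, and the integral in the claim is at most $C\int_S\phi J$. So it suffices to show $J(x_n)\to0$ in probability in the weighted view.

Take any subsequence along which the views converge in law, and realize the convergence almost surely. Away from the limiting edges, the potentials solve $\Delta\phi=2\phi$, so their gradients converge pointwise. The $L^4$ bound upgrades this to convergence of $\nabla\log\phi$ in $L^2(B(o,1))$. The limit has $\phi(o)=1$, so it satisfies $|\nabla\log\phi|\le1$ by Lemma \ref{L:limit}.
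\end{proof}

Suppose the surfaces have gap $\beta\in(0,1/4)$ and that $\int_Sf=o(|S|)$ along a subsequence. By (\ref{E:gap}), the bilinear form
$$\cE(u,v)=\int_S\nabla u\cdot\nabla v-\beta\int_Suv+\frac\beta{|S|}\int_Su\int_Sv$$
is positive semidefinite. Claim 1 and (\ref{E:mass}) give
\begin{equation}\label{E:ff}
\cE(f,f)\le C\left(\tfrac14-\beta\right)|S|+o(|S|).
\end{equation}

Let $\psi=\min(1,\dist(\cdot,E))$. This function is $1$-Lipschitz, so
\begin{equation}\label{E:gg}
\cE(\psi f,\psi f)\le\int_S|\nabla(\psi f)|^2\le C|S|.
\end{equation}
Because at most $C$ edges meet $B(x,2)$, we have $\int_{B(x,1)}\psi\ge c$ for every $x$. Lemma \ref{L:local} and (\ref{E:avg}) then give $\int_S\psi f^2\ge c|S|$.

Away from the edges, $f\Delta f=\frac12\Delta\phi-|\nabla f|^2=f^2-|\nabla f|^2$. Integrate by parts against $(\psi-s)^+f$ and let $s\searrow0$. There is no boundary term at the cusps, because $S$ is complete and $f\in W^{1,2}(S)$. With Claim 1 we obtain
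$$\int_S\nabla f\cdot\nabla(\psi f)=-\int_S\psi\left(f^2-|\nabla f|^2\right)\le-\frac34\int_S\psi f^2+o(|S|).$$
Hence $\cE(f,\psi f)\le-c|S|+o(|S|)$. By the Cauchy--Schwarz inequality for $\cE$, together with (\ref{E:ff}) and (\ref{E:gg}),
$$c^2\le C\left(\tfrac14-\beta\right).$$
The constants depend only on $d$. So this is false for $\beta=\beta_0$ close enough to $1/4$.
\end{proof}

\section{Rigidity and the density gap}\label{S:rigid}

\subsection{Convexity under shearing}

\begin{defn}
A {\bf motion} consists of the following data:
\begin{itemize}
\item a locally finite ideal triangulation of $\HH$, with a real number $b_j$ for each side $j$;
\item a set of centers, and for each center $x$ a closed triangle $T(x)$ containing $x$ and a point $x(1)\in T(x)$.
\end{itemize}
At time $t\in[0,1]$ we reglue the triangles, adding $tb_j$ to the shear along $j$. Inside the rigid triangle $T(x)$, the point $x(t)$ moves at constant speed along the geodesic from $x(0)=x$ to $x(1)$. If the segment $e$ joins the centers $x$ and $y$, then $\ell_e(t)$ denotes the distance from $x(t)$ to $y(t)$ at time $t$.
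\end{defn}

The function $\ell_e$ involves only the finitely many triangles between $T(x)$ and $T(y)$. At each time they form a convex ideal polygon.

We use a standard fact. The distance between two constant speed geodesics in $\HH$ is a convex function of time. If it is affine on an interval, then both paths lie on a single geodesic line. Stationary paths are allowed here.

\begin{lem}\label{L:convex}
In any motion, each $\ell_e$ is convex. Moreover, let $E'$ be a set of segments joining centers, with $\ell_e$ constant for all $e\in E'$. Let $z$ be a point of a side $j$. If the members of $E'$ containing $z$ enter both open half-planes bounded by $j$, then $b_j=0$.
\end{lem}

\begin{proof}
Let $e$ join $x$ to $y$, and let $j_1,\dots,j_k$ be the sides separating $T(x)$ from $T(y)$, in order. Fix times $t_0<t_1$. At each of these times, the geodesic from $x(t)$ to $y(t)$ meets $j_i$ at a point $z_i(t)$. At intermediate times, let $z_i(t)$ move along $j_i$ at constant speed. Because the shear is affine in $t$, the speed is constant as seen from either adjacent triangle. The two velocities differ by $b_{j_i}$.

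The broken path $x(t),z_1(t),\dots,z_k(t),y(t)$ consists of {\bf pieces}, each of which lies in one triangle and has convex length. Its total length is at least $\ell_e(t)$, with equality at $t_0$ and $t_1$. So $\ell_e$ is convex.

Now suppose $\ell_e$ is constant, and take $t_0=0$, $t_1=1$. Then every piece has affine length, and the broken path is a geodesic at all times. Consider a piece with positive length at time $0$. By the fact above, as seen from its triangle, both its endpoints stay on the line containing $e$. If one of these endpoints is $z_i$ and $j_i$ is transverse to $e$, then $z_i$ is stationary in that triangle.

Suppose some $e\in E'$ crosses $j$ transversally at an interior point of $e$. The pieces on both sides of the crossing have positive length. So the crossing point is stationary in both triangles, and $b_j=0$.

Otherwise $z$ is a center $x$, and there are $e,e'\in E'$ leaving $x$ into opposite open half-planes. Say $e'$ enters the half-plane containing $T(x)$. Assume $b_j\ne0$. For the segment $e$ we have $j_1=j$ and $z_1(0)=x$. Its second piece has positive length. So $z_1$ is stationary in the triangle across $j$ from $T(x)$, and moves along $j$ at speed $|b_j|$ as seen from $T(x)$. Since the first piece of $e$ has affine length, $x(t)$ stays on $j$. But $x(t)$ also stays on the line containing $e'$, so it is stationary.

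Thus for small $t>0$ the broken path for $e$ runs a positive distance along $j$ and then leaves $j$ transversally. This is not a geodesic, which is a contradiction.
\end{proof}

Shearing is discontinuous, whereas stresses are tested against smooth tensors. The next lemma connects the two.

\begin{lem}\label{L:smooth}
Let $w,w'\in[0,\tau]^{\cC_n}$ and write $S_{n,w}=\G\backslash\HH$. Consider a $\G$-invariant motion on the triangulation of $S_{n,w}$ with $b_j=s_j(w')-s_j(w)$. Suppose the centers form a $(d/2)$-packing and have speed at most $C$. Then there is a $\G$-invariant tensor $q$ with $\|q\|\le C$ such that $\Lambda_e(q)=\ell_e'(0)$ for every segment $e$ joining two centers.
\end{lem}

\begin{proof}
Hold one triangle of $\HH$ still. The initial velocity of any other triangle $T$ is a Killing field $V_T$. The fields of the two triangles at a side $j$ differ by $b_j$ times the unit translation along $j$. For $\gamma\in\G$, the Killing field $V_{\gamma T}-\gamma_*V_T$ does not depend on $T$.

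We first show that $|V_T-V_{T'}|\le C$ on $B(p,2)$ whenever $T$ and $T'$ both meet this ball. Join the triangles by a segment in the ball. The segment meets boundedly many of the horoballs from \S\ref{S:family}, and it crosses boundedly many sides outside of them. So it is enough to bound the contribution of one horoball. Put its center at $\infty$. The sides crossed are vertical lines over points $x_0<\dots<x_k$. Up to sign they contribute the field $\sum_ib_i(z-x_i)\,\partial_z$, where $b_i$ is the number on the $i$th line. The partial sums of the $b_i$ are bounded, by Lemma \ref{L:family}(2). For $z\in B(p,2)$, summation by parts gives
$$\Big|\sum_ib_i(z-x_i)\Big|\le C\big(|z-x_k|+x_k-x_0\big)\le C\operatorname{Im}z,$$
since $z$ is within bounded hyperbolic distance of each of the lines. This is the required bound. A Killing field which is bounded on a ball also has bounded derivatives there.

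Let $\chi_p$ be the bump function from Lemma \ref{L:airy}, and let $T_p$ be the triangle containing $p$. Put $\xi_0=\int_\HH\chi_pV_{T_p}\,\dee p$. At a center $x$, the vector $\xi_0(x)$ is within $C$ of the true velocity $V_{T(x)}(x)+\dot x(0)$. Extend the difference by radial parallel transport, multiply it by a fixed radial cutoff supported in $B(x,d/4)$, and add it to $\xi_0$. Doing this at every center gives a smooth field $\xi$ which equals the true velocity at each center.

On each unit ball, $\xi$ differs from a Killing field by a field of $C^5$ norm at most $C$. Also $\gamma_*\xi-\xi$ is Killing for every $\gamma\in\G$. Therefore the Lie derivative $q=\mathcal L_\xi\bg$ is $\G$-invariant and $\|q\|\le C$. Since $\bg$ has constant curvature, $\dot K(q)=0$ and so $u_q=0$. Finally, $\frac12q(v,v)$ is the derivative of $\langle\xi,v\rangle$ along $e$. So $\Lambda_e(q)=\ell_e'(0)$ by the first variation formula.
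\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
It suffices to find $\eps_0>0$ and $S_n\to\HH$ with $N(S_n,d-\eps_0)\le a_*-\eps_0$ for all $n$. Indeed, the definition of $a_*$ then provides $\eps\le\eps_0$ and $S_n'\to\HH$ with $N(S_n',d+\eps)\ge a_*-\eps_0/2$. Assume that no such $\eps_0$ and $S_n$ exist.

Choose covers $S_{n,0}\to\HH$ as in \S\ref{S:family}, with a fixed gap larger than the constant $\beta_0$ of Proposition \ref{P:spread}. Fix $\tau>0$ so small that every $F_w$ is $2$-bi-Lipschitz and every $S_{n,w}$ has gap $\beta_0$. Let
$$W_n=\{0,\tau/n,2\tau/n,\dots,\tau\}^{\cC_n}.$$
For every choice of $w_n\in W_n$ we have $S_{n,w_n}\to\HH$. So by our assumption there are $\eps_n\to0$ such that each $S_{n,w}$ with $w\in W_n$ has a $(d-\eps_n)$-packing $P_{n,w}$ of density at least $a_*-\eps_n$.

Proposition \ref{P:stress} applies to every sequence $(w_n)$, so its conclusion is uniform in $w$. Hence there are $\kappa_n\to0$, with $\kappa_n\ge\eps_n$, such that every $P_{n,w}$ has a $\kappa_n$-stress. From now on, edges are defined using $\kappa_n$.

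We compare these packings by pulling them back to $S_{n,0}$. The set $F_w^{-1}(P_{n,w})$ is a $(d/4)$-packing. So it lies in the part of $S_{n,0}$ with injectivity radius at least $d/8$. Partition this part into the Voronoi {\bf cells} of a maximal $(d/100)$-separated subset. There are at most $Cn$ cells, and each contains at most one center. Lift the cells to $\HH$. The {\bf type} of $w$ is the following invariant data:
\begin{itemize}
\item the set of lifted cells which contain a center;
\item for each of them, a lifted triangle containing that center, with ties broken equivariantly;
\item the set of pairs of lifted cells whose centers are joined by an edge.
\end{itemize}

\noindent{\bf Claim 1}. There are at most $C^n$ types.

\begin{proof}[Proof of Claim 1]
The first and third items take at most $C^n$ values, because each cell has boundedly many possible neighbors. For the second item, let $y$ be the function on $S_{n,0}$ which is the height in each spike, normalized as in the proof of Lemma \ref{L:family}, and is $1$ elsewhere. A lifted cell at height $y$ meets at most $Cy$ triangles. The function $\log y$ is $1$-Lipschitz, and the disks of radius $d/200$ around the points of the separated set are embedded and disjoint. So the logarithm of the number of choices is at most $C\int_{S_{n,0}}(1+\log y)$. This is at most $Cn$, because $\int_1^\infty y^{-2}\log y\,\dee y<\infty$.
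\end{proof}

\noindent{\bf Claim 2}. There are $w_n,w_n'\in W_n$ of the same type such that the numbers $b_j=s_j(w_n')-s_j(w_n)$ satisfy
\begin{equation}\label{E:apart}
\lim_{\eta\searrow0}\limsup_{n\to\infty}\frac1n\#\{j\in\cC_n:|b_j|\le\eta\}=0.
\end{equation}

\begin{proof}[Proof of Claim 2]
By Claim 1, some type is shared by a proportion at least $C^{-n}$ of $W_n$. Fix $w_n$ of this type, and fix $\alpha>0$.

Since $S_{n,0}\to\HH$, all but $o(n)$ sides are diagonals of quadrilaterals with four distinct sides. Each quadrilateral shares a side with at most $12$ others. So for large $n$, any set of at least $\alpha n$ sides contains at least $\alpha n/20$ whose quadrilaterals have distinct and pairwise disjoint sides. If $w'$ is uniform in $W_n$, their shears are independent by Lemma \ref{L:family}(1). Thus the probability that $|s_j(w')-s_j(w_n)|\le\eta$ for at least $\alpha n$ sides is at most
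$$2^{3n}\left(4\eta/\tau+1/n\right)^{\alpha n/20}.$$
For small $\eta=\eta(\alpha)$ this is $o(C^{-n})$. So the probability still tends to zero after conditioning $w'$ to have the type of $w_n$. A diagonal choice over $\alpha=1,1/2,1/3,\dots$ gives $w_n'$.
\end{proof}

Write $S=S_{n,w_n}$. Let $\omega$ be the stress on $P_{n,w_n}$ and let $\phi$ be its potential. The common type matches each center $x$ of $P_{n,w_n}$ with a center of $P_{n,w_n'}$ in the same triangle $T(x)$. Let $x(1)$ be the position of the latter in that triangle. By Lemma \ref{L:family}(3), $\dist(x,x(1))\le C$. Together with the numbers $b_j$, this defines an invariant motion.

At time $1$ the motion arrives at the packing $P_{n,w_n'}$ of $S_{n,w_n'}$. The two packings have the same edges, so $\ell_e(0)$ and $\ell_e(1)$ both lie within $\kappa_n$ of $d$. By convexity, every edge satisfies
$$\ell_e'(0)\le\ell_e(1)-\ell_e(0)\le2\kappa_n.$$
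On the other hand, Lemma \ref{L:smooth} and Definition \ref{D:stress} give $\big|\sum_{\G\backslash E}\omega_e\ell_e'(0)\big|\le C\kappa_n|S|$. Combining these,
\begin{equation}\label{E:still}
\sum_{e\in \G\backslash E}\omega_e|\ell_e'(0)|\le C\kappa_n|S|.
\end{equation}

Now take the uniform view of the stress together with the motion. These views are tight. For the stress this was noted in \S\ref{S:limits}. The triangulations are $2$-bi-Lipschitz images of the Farey tessellation, and the viewpoint is uniform within its triangle. The numbers $b_j$ and the speeds of the centers are bounded. So we may pass to a subsequential limit in law. It consists of a motion, weighted edges, and a function $\phi$ satisfying (\ref{E:airy}). Let $T_0$ be the triangle containing $o$.

\medskip\noindent{\bf Claim 3}. With positive probability the limit has all of the following properties.
\begin{enumerate}
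\item[(a)] $\phi>0$ everywhere.
\item[(b)] $\int_{T_0}\phi<\infty$.
\item[(c)] $b_j\ne0$ for each side $j$ of $T_0$.
\item[(d)] $\ell_e$ is constant for every edge with $\omega_e>0$.
\end{enumerate}

\begin{proof}[Proof of Claim 3]
The variables $\sqrt{\phi(o)}$ are bounded in $L^2$ by (\ref{E:mass}). Their means are bounded below by Proposition \ref{P:spread}. So in the limit $\phi(o)>0$ with positive probability, and (a) follows from Lemma \ref{L:limit}.

The other properties hold almost surely. Before the limit, $T_0$ is a uniformly random triangle of $S$. So (b) follows from (\ref{E:mass}) and Fatou's Lemma, and (c) follows from (\ref{E:apart}). By (\ref{E:still}), the sum of $\omega_e|\ell_e'(0)|$ over the edges meeting any fixed ball tends to zero in mean. Each $\ell_e'(0)$ depends continuously on finitely many of the data. So every limiting edge of positive weight has $\ell_e'(0)=0$ and $\ell_e(0)=\ell_e(1)=d$. A convex function with these properties is constant.
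\end{proof}

Fix a realization satisfying (a)--(d), and let $j$ be a side of $T_0$. Apply Lemma \ref{L:convex} to the set of edges of positive weight, which is locally finite. Since $b_j\neq 0$, every point $z\in j$ is the center of a small open half-disk, bounded by $j$, which meets no such edge.

On this half-disk $\Hess\phi=\phi\bg$, by (\ref{E:airy}). So there $\phi$ is the restriction of a linear function in the hyperboloid model. By continuity, $\phi''=\phi$ along $j$ near $z$. As $z$ is arbitrary,
$$\phi(s)=\alpha_+e^s+\alpha_-e^{-s}$$
along the whole of $j$, where $s$ is arc length. By (a), one of the coefficients is positive.

Put the corresponding end of $j$ at $\infty$, and let $T_0$ have vertices $0,1,\infty$. The inequality $\phi(y)\le C\phi(x)$ of Lemma \ref{L:local} passes to the limit. So there is $\alpha>0$ with $\phi(x+iy)\ge\alpha y$ for all $x\in[0,1]$ and all $y$ larger than some $y_1$. Hence
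$$\int_{T_0}\phi\ge\alpha\int_{y_1}^\infty y\,\frac{\dee y}{y^2}=\infty.$$
This contradicts (b) and proves the theorem.
\end{proof}

\section{Gibbs measures and entropy}\label{S:app}

In this section $\eps,a_0,a_1,S_n,S_n'$ are as in Theorem \ref{thm:gap}.

\subsection{Proof of Theorem \ref{thm:gibbs}}

Given $S=\G\backslash\HH$, let $P$ be a Poisson process of intensity $\lambda$ on $S$, conditioned to lift to a $d$-packing. Let $g\G$ be an independent uniform point of $G/\G$. The law $\mu_{S,\lambda}$ of $gP$ is an invariant measure on $X_d$, and
\begin{equation}\label{E:density}
\den(\mu_{S,\lambda})=\frac{\E|P|}{|S|}=\frac1{|S|}\frac{\partial\log Z(S,\lambda)}{\partial\log\lambda}.
\end{equation}

\begin{lem}\label{L:gibbs}
Along any sequence of surfaces converging to $\HH$, every weak* limit point of $\mu_{S,\lambda}$ is an invariant Gibbs measure.
\end{lem}

\begin{proof}
It is enough to check the Gibbs property for the balls $B=B(o,R)$. If the injectivity radius at $g^{-1}o$ exceeds $R+d$, then conditionally on $g\G$ the packing $gP$ has this property exactly. That event has probability tending to $1$.

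The Gibbs distribution in $B$ depends continuously on the packing, at every packing with no center on $\partial B$. This is because a Poisson process almost surely has no point at distance exactly $d$ from a given center. An invariant measure almost surely has no center on $\partial B$. So the property passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Let $\mu$ and $\mu'$ be limit points of $\mu_{S_n,\lambda}$ and $\mu_{S_n',\lambda}$. Both are invariant Gibbs measures, and $\den(\mu)\le a_0$.

Let $v=|B_{\eps/2}|$ and assume $\lambda>\max(1,1/v)$. Moving each center of a $(d+\eps)$-packing by less than $\eps/2$ gives a $d$-packing. Therefore
\begin{equation}\label{E:Zlower}
\log Z(S_n',\lambda)\ge a_1|S_n'|\log(\lambda v).
\end{equation}
Also $\log Z(S,1)\le|S|$, and $\log Z$ is convex in $\log\lambda$. So (\ref{E:density}) gives
$$\den(\mu')\ge\frac{a_1\log(\lambda v)-1}{\log\lambda}.$$
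The right side tends to $a_1$ as $\lambda\to\infty$. So we may take $\delta=(a_1-a_0)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pressure}]
The functions $|S|^{-1}\log Z(S,\lambda)$ are convex in $\log\lambda$ and lie between $0$ and $\lambda$. Pass to subsequences so that they converge to $p_0$ along $S_n$ and to $p_1$ along $S_n'$.

For small $\lambda$ the Gibbs measure is unique. By Lemma \ref{L:gibbs}, the derivatives (\ref{E:density}) then have the same limit along both sequences. So $p_0=p_1$ near $0$. For large $\lambda$ we have $p_0(\lambda)\le1+a_0\log\lambda<p_1(\lambda)$, by (\ref{E:Zlower}). Thus $p_0$ and $p_1$ cannot both be analytic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Suppose $h_\Si(G,X_d,A)\ne-\infty$. Along a subsequence there are maps $\Phi_n:G/\G_n\to X_d$ whose equivariance errors tend to zero on compact subsets of $G$, and which push normalized volume to measures approaching $A$. We use them to pack $S_n$.

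For $g\in G$, put $Q(g)=g^{-1}\Phi_n(g\G_n)$ and $p(g)=g^{-1}o$. Fix $0<\eta<\min(\eps,d/4,1)$ and $R=3d+6$. Say that $g'$ {\bf agrees} with $g$ if each point of $Q(g)$ or $Q(g')$ lying in $B(p(g),R)$ is within $\eta/2$ of a point of the other set. By Markov's inequality, there is a set of {\bf good} cosets $g\G_n$, of proportion $1-o(1)$, with the following property: among the $g'$ with $\dist(p(g),p(g'))\le R$, those which do not agree with $g$ have Haar measure $o(1)$, uniformly in $g$.

Let $Y$ be the union of the sets $Q(g)\cap B(p(g),1)$ over all good $g$. It is $\G_n$-invariant. Suppose $y_1,y_2\in Y$ come from $g_1,g_2$ and $\dist(y_1,y_2)<d-\eta$. Then $\dist(p(g_1),p(g_2))<d+2$. So for large $n$, some $g'$ agrees with both $g_1$ and $g_2$. Hence $y_2$ is within $\eta$ of a point of the $d$-packing $Q(g_1)$, and that point must be $y_1$.

Thus $Y$ is a union of clusters of diameter at most $\eta$ which are at least $d-\eta$ apart. The torsion-free group $\G_n$ permutes them freely. Choosing one point from each cluster equivariantly gives a $(d-\eps)$-packing $P$ of $S_n$. For good $g$,
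$$\#\big(Q(g)\cap B(p(g),1)\big)\le\#\big(P\cap B(p(g),1+\eta)\big).$$
The left side is bounded for all $g$. So averaging over $G/\G_n$ and letting $n\to\infty$ gives $a_1|B_1|\le a_0|B_{1+\eta}|$. This is false for small $\eta$. So $h_\Si(G,X_d,A)=-\infty$.

For $\Si'$, take a $(d+\eps)$-packing of $S_n'=\G_n'\backslash\HH$ with $M\ge a_1|S_n'|$ centers. Fix $k$. Around each center, choose $k$ equally spaced points on the circle of radius $\eps/4$. Replacing each center by one of its $k$ points gives $k^M$ different $d$-packings $P$. Each defines an exactly equivariant map $g\G_n'\mapsto gP$, which pushes normalized volume into $A$.

A greedy choice yields at least $2^{-M}k^{M/2}$ of these packings, any two of which differ in at least half of their centers. The corresponding maps are $\eta_k$-separated for some $\eta_k>0$ independent of $n$. Therefore $h_{\Si'}(G,X_d,A)\ge c\log(\sqrt k/2)$ for all $k\ge4$. Now let $k\to\infty$.
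\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poisson}]
The set $A$ is nonempty, so it contains every optimally dense measure. By Theorem \ref{thm:entropy} these have $\Si$-entropy $-\infty$. In fact, the proof shows that every invariant measure of density greater than $a_0$ has $\Si$-entropy $-\infty$.

On the other hand, a factor of a Poisson process has nonnegative $\Si$-entropy. To see this, approximate the factor map in measure by a map which depends only on the points in a compact subset of $G$. Apply it to a Poisson process on $G/\G_n$. The expected equivariance error is small for large $n$. Values at distant points are independent, so the pushforward of normalized volume is concentrated near the law of the factor. Hence $\Map_n(U,\delta,\cO)$ is eventually nonempty. (Liu \cite{Liu26} proves the stronger statement that nontrivial factors have positive entropy.)

So Poisson factors on $X_d$, and their weak* limits, have density at most $a_0<a_1$.
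\end{proof}

\section{Open Questions}\label{S:oq}

\begin{enumerate}
\item Do hard spheres of every radius have a phase transition in hyperbolic space of dimension at least $3$? Our proof needs a family of manifolds whose dimension is proportional to their volume, and Mostow rigidity excludes this.

\item The proof gives no value for $\lambda_0$ or $\delta$. How do the best constants behave as $d\to0$? In particular, does $d^2\lambda_0$ stay bounded? This is the scale on which a Euclidean transition would appear, and Theorem \ref{thm:gibbs} says nothing about it.

\item Can the surfaces $S_n$ in Theorem \ref{thm:gap} be taken to be Weil--Petersson random?

\item Are there infinitely many ergodic invariant Gibbs measures when $\lambda$ is large?

\item Which of the functions $p_0,p_1$ in the proof of Corollary \ref{cor:pressure} fails to be analytic? Does analyticity fail for every sofic approximation to $G$?
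\end{enumerate}

\appendix

\section{Notation index}\label{S:ni}

\begin{itemize}
\item $d$ is the diameter of the disks, $\lambda$ is the activity, and $X_d$ is the space of $d$-packings;
\item $|S|$ is the area of $S$ and $N(S,d)$ is its largest packing density;
\item $a_*$ is the supremum of the asymptotic packing densities at diameters greater than $d$;
\item $S_{n,w}$ is the surface with Penner coordinates $w$, sides $\cC_n$ and shears $s_j(w)$;
\item $E$ is the set of edges and $\Lambda_e(q)$ is the first variation of the length of $e$;
\item $\omega$ is a stress, $\sigma$ is its bending measure and $\phi$ is its potential;
\item $b_j$ and $\ell_e(t)$ are the shearing rates and edge lengths of a motion.
\end{itemize}

\end{document}
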